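\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remark1}{Remark 1}
\newtheorem*{remark2}{Remark 2}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Nb}{\bar{N}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mL}{\mathcal{L}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title{Bi-invariant operators on $L^p(SL(2,\RR))$}
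\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $L^p(SL(2,\RR))$, $1<p<\infty$, carries a non-trivial bounded operator commuting with both left and right translations if and only if $4/3<p<4$. In this range we prove a multiplier theorem for the Casimir operator, which covers its resolvent and the projection onto each discrete series, and a joint multiplier theorem for the $K$-invariant sublaplacian and the derivative along $K$. The negative half of the result holds on every connected semisimple Lie group with finite centre and no compact factors.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=SL(2,\RR)$ and $K=SO(2)$. We regard the matrices
\[
X=\frac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
Y_1=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Y_2=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
as left-invariant vector fields, and form the sublaplacian $L=-Y_1^2-Y_2^2$ and the Casimir operator $\Omega=L+X^2$. For $n\in\frac12\ZZ$ let $\mP_n$ be the projection onto the functions of $K$-type $n$, on which $-iX$ acts as $n$. A joint spectral multiplier of the commuting pair $(L,-iX)$ can then be written as
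\begin{equation}\label{eq:joint}
M(L,-iX)=\sum_{n\in\frac12\ZZ}M(\Omega+n^2,n)\,\mP_n .
\end{equation}

The term $n=0$ lives on the hyperbolic plane. Its $L^p$ theory was developed by Clerc and Stein \cite{CS}, Stanton and Tomas \cite{ST}, Anker \cite{A} and Ionescu \cite{I}, among others. Ricci and Wr\'obel \cite{RW} extended the Stanton--Tomas theorem to each single term of \eqref{eq:joint}. They proposed the study of the whole sum, and asked whether their bounds, which grow faster than exponentially in $n$, can be made polynomial or uniform. The later $L^p$--$L^q$ theory of Kumar, Rana and Ruzhansky \cite{KRR} also keeps the $K$-types fixed.

The basic case of the whole sum is the one in which all $K$-types see the same function of $\Omega$. The operator is then \emph{bi-invariant}: it commutes with left and with right translations. Linear combinations of translations by central elements are bi-invariant, and we call them \emph{trivial}. On $L^2(G)$ the Plancherel theorem provides many others. On $L^1(G)$ there are no others, by the theorem of Greenleaf, Moskowitz and Rothschild on central measures \cite{GMR}. Our main result decides what happens in between.

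\medskip
\noindent\emph{For $1<p<\infty$, there is a non-trivial bounded bi-invariant operator on $L^p(G)$ if and only if $4/3<p<4$. The same condition is necessary and sufficient for the $L^p$ boundedness of the projection onto any one discrete series representation.}
\medskip

This is Corollary \ref{cor:main}. The positive half comes from Theorem \ref{thm:mult}: for $4/3<p<4$, a function of $\Omega$ is bounded on $L^p(G)$ if it is holomorphic in the Clerc--Stein region and is a symbol of any negative order, there and on the discrete spectrum. The negative half is Theorem \ref{thm:rigid}, which holds with the same exponents for all connected semisimple groups with finite centre and no compact factors.

The $L^p$ theory of convolution on the group itself, as opposed to $G/K$, goes back to Kunze and Stein \cite{KS}; see also \cite[Part III]{St}. We have not found in the literature a non-trivial bi-invariant operator bounded on some $L^p$, $p\ne2$, of a noncompact simple Lie group, and the flat model suggests that none should exist. Indeed, $\Omega$ is the wave operator of three-dimensional anti-de Sitter space. Kenig and Tomas \cite{KT1,KT2}, using Fefferman's Kakeya construction \cite{F}, showed that the resolvent of the wave operator on $\RR^3$ is unbounded on $L^p$ for every $p\neq2$. On $G$ this obstruction survives for multipliers of order zero (Proposition \ref{pro:zero}), but it disappears for multipliers of negative order.

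We do not decompose into $K$-types, and we use no expansions of spherical functions. Instead we write the convolution kernel as a superposition of the functions $e^{i\omega\tr g}$, and take the Fourier transform in the two unipotent variables of the open Bruhat cell. This transform is familiar from the Kuznetsov formula \cite{CPS}. It converts the problem into a space-time estimate for the operators $e^{it\sqrt{D_xD_y}}$ on $\RR^2$. The deep external input is the sharp local smoothing theorem in $2+1$ dimensions of Guth, Wang and Zhang \cite{GWZ}, in the form given by Gao, Liu, Miao and Xi \cite{GLMX}. We need a version that is invariant under Lorentz boosts, which is Lemma \ref{lem:boost}.

Section \ref{sec:pre} fixes notation. In Section \ref{sec:central} we compute and estimate the kernel of a function of $\Omega$. Section \ref{sec:est} contains the main $L^p$ estimate, Proposition \ref{pro:key}. The negative result is proved in Section \ref{sec:rigid} and the multiplier theorem in Section \ref{sec:mult}. In Section \ref{sec:joint} we return to \eqref{eq:joint} and prove a Marcinkiewicz theorem for the whole sum. For $4/3<p<4$ and multipliers of negative order it gives, in particular, bounds for the single terms that are uniform in $n$. We also compute the $L^p$ spectrum of $\Omega$, which is a parabolic region together with a sequence of points when $4/3<p<4$, and is all of $\CC$ otherwise.

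We have not tried to minimize the number of derivatives in our hypotheses. Whether other noncompact simple groups have non-trivial bi-invariant operators for $4/3<p<4$, $p\neq2$, is left open.

\section{Preliminaries}\label{sec:pre}

\subsection{General notation}
As in \cite{RW} we put
\[
\gamma(s)=s(1-s),\qquad \delta(p)=\Big|\frac1p-\frac12\Big|,\qquad S_t=\Big\{s\in\CC:\Big|\Real s-\frac12\Big|\le t\Big\}.
\]
We abbreviate $\sigma=2\delta(p)$, so that $4/3<p<4$ means $\sigma<1/2$. Let $\DD=\{1,\frac32,2,\dots\}$. We write $\DD^+$ for the set of integers in $\DD$, and $\DD^-=\DD\setminus\DD^+$.

Let $1<p<\infty$, $p\ne2$, and $\beta\ge0$. The space $\mM_{p,\beta}$ consists of the functions $m$ on $S_{\delta(p)}\cup\DD$ with the following properties. On the strip, $m(s)=m(1-s)$, $m$ is holomorphic in the interior, and its derivatives of order at most $10$ are continuous up to the boundary. Moreover, with $\Delta m(s)=m(s+1)-m(s)$,
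\[
\|m\|_{p,\beta}=\max_{0\le j\le10}\Big(\sup_{s\in S_{\delta(p)}}(1+|s|)^{\beta+j}|m^{(j)}(s)|+\sup_{s\in\DD}s^{\beta+j}|\Delta^jm(s)|\Big)<\infty .
\]
No relation is imposed between the values on the strip and those on $\DD$. We call $m$ \emph{rapidly decreasing} if it lies in $\mM_{p,\beta}$ for all $\beta$.

The Fourier transform on $\RR$ is $\hat h(\omega)=\int h(u)e^{-i\omega u}\,du$. On $\RR^2$ we use coordinates $(x,y)$ and dual coordinates $(\xi,\eta)$, and $\Box=D_xD_y$ is the operator with symbol $\xi\eta$. Since $\xi\partial_\xi$ and $\eta\partial_\eta$ act on $E(c\xi\eta)$ as $b\partial_b$ acts on $E(b)$, the Marcinkiewicz multiplier theorem gives
\begin{equation}\label{eq:marc}
\|E(c\Box)\|_{L^p(\RR^2)\to L^p(\RR^2)}\le C_p\max_{0\le j\le2}\sup_{b\neq0}|(b\partial_b)^jE(b)|,\qquad c\ne0,\quad1<p<\infty .
\end{equation}

The constants in $\lesssim$ and $\approx$ may depend on $p$, $\beta$, $\ve$ and on fixed cutoff functions. We write $\mD(G)=C_c^\infty(G)$, and $\|k\|_{Cv_p}$ is the norm of $f\mapsto f*k$ on $L^p(G)$.

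\subsection{The group $G=SL(2,\RR)$}
Outside a null set, $G$ is parametrized by
\[
g(x,y,r)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}0&-r\\1/r&0\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}
=\frac1r\begin{pmatrix}x&xy-r^2\\1&y\end{pmatrix},
\]
where $x,y\in\RR$ and $r\in\RR^*=\RR\setminus\{0\}$. Haar measure is a constant multiple of $|r|^{-3}\,dx\,dy\,dr$. Multiplying out the matrices we find
\begin{equation}\label{eq:trace}
\tr\big(g(x',y',r')^{-1}g(x,y,r)\big)-2=\frac{(r-r')^2-(x-x')(y-y')}{rr'} .
\end{equation}

We shall also use the fact that
\begin{equation}\label{eq:pull}
v\mapsto v\circ\tr\quad\text{is continuous from }L^1_{loc}(\RR)\text{ to }L^1_{loc}(G).
\end{equation}
Away from $\pm e$ the trace is a submersion. Near $\pm e$ it has the form $\pm(2+z_1^2+z_2^2-z_3^2)$ in Morse coordinates, and it suffices to integrate first in $(z_1,z_2)$ using polar coordinates.

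\section{Fourier analysis of central kernels}\label{sec:central}

\subsection{Characters and the inversion formula}
For the facts in this subsection see \cite[Chapters X and XI]{Kn}; the parametrization is that of \cite{RW}. The Plancherel measure is carried by the principal series $\pi^\pm_{i\la}$, $\la>0$, and the discrete series $\pi_s^\pm$, $s\in\DD$. On these $\Omega$ acts by $\gamma(\frac12+i\la)$ and $\gamma(s)$, respectively. For a bounded Borel function $m$ on $S_0\cup\DD$ with $m(s)=m(1-s)$ on $S_0$, we denote by $T_m$ the operator on $L^2(G)$ that acts by $m(\frac12+i\la)$ on $\pi_{i\la}^\pm$ and by $m(s)$ on $\pi_s^\pm$. Thus $T_m=M(\Omega)$ with $M\circ\gamma=m$, and $T_m$ is bi-invariant.

Let $\Theta_\la^\pm$ be the character of $\pi^\pm_{i\la}$, and let $\Theta_s$ be the sum of the characters of $\pi_s^+$ and $\pi_s^-$. They are functions of $\tau=\tr g$. For $t>0$ and $0<\theta<\pi$,
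\begin{align*}
\Theta^\pm_\la(2\cosh t)&=\frac{\cos2\la t}{\sinh t},&\Theta^\pm_\la(2\cos\theta)&=0,\\
\Theta_s(2\cosh t)&=\frac{e^{-(2s-1)t}}{\sinh t},&\Theta_s(2\cos\theta)&=-\frac{\sin(2s-1)\theta}{\sin\theta}.
\end{align*}
Moreover $\Theta_\la^\pm(-\tau)=\pm\Theta_\la^\pm(\tau)$, and $\Theta_s(-\tau)=\pm\Theta_s(\tau)$ for $s\in\DD^\pm$. All these functions are bounded by $2|\tau^2-4|^{-1/2}$.

Put $\nu^+(\la)=\la\tanh\pi\la$ and $\nu^-(\la)=\la\coth\pi\la$, and normalize Haar measure suitably. If $m$ is rapidly decreasing, the Plancherel formula and Fubini's theorem give $T_mf=f*\kappa$ for $f\in\mD(G)$, where $\kappa=(\kappa^++\kappa^-)\circ\tr$ and
\begin{equation}\label{eq:kappa}
\kappa^\pm=\int_0^\infty m(\tfrac12+i\la)\,\Theta_\la^\pm\,\nu^\pm(\la)\,d\la+\sum_{s\in\DD^\pm}(s-\tfrac12)\,m(s)\,\Theta_s .
\end{equation}

\subsection{Estimates for the kernel}
In this subsection $0<\sigma<1/2$ and $0<\beta<1$. We shall use the decreasing function
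\[
\varpi(u)=\begin{cases}u^{(\beta-1)/2},&0<u\le1,\\ u^{-\sigma}(1+\log u)^{-2},&u\ge1.\end{cases}
\]
The functions $\kappa^\pm$ are not integrable near $\tau=\pm2$ uniformly in $m$. We therefore estimate their primitives.

\begin{lem}\label{lem:kernel}
Let $m$ be rapidly decreasing. There are absolutely continuous functions $h^\pm$ on $\RR$, depending linearly on $m$, such that $(h^\pm)'\in L^1(\RR)$,
\begin{equation}\label{eq:kh}
\kappa^\pm(\tau)=(h^\pm)'(\tau-2)\pm(h^\pm)'(-\tau-2),
\end{equation}
and
\begin{equation}\label{eq:hest}
|(u\partial_u)^jh^\pm(u)|\lesssim\|m\|_{p,\beta}\,\varpi(|u|),\qquad u\neq0,\quad0\le j\le7 .
\end{equation}
\end{lem}

\begin{proof}
Let $z(\tau)$ be a root of $z+z^{-1}=\tau$ with $|z|\le1$, and set
\[
H^\pm_{disc}(\tau)=-\sum_{s\in\DD^\pm}m(s)\Real\big(z(\tau)^{2s-1}\big).
\]
Let $c^+=0$ and $c^-=\frac12m(\frac12)$. Define $H_{cont}^\pm(\tau)=-c^\pm$ for $|\tau|\le2$,
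\[
H^\pm_{cont}(2\cosh t)=-c^\pm+\int_0^\infty m(\tfrac12+i\la)\frac{\nu^\pm(\la)}{\la}\sin2\la t\,d\la,\qquad t>0,
\]
and $H_{cont}^\pm(-\tau)=\mp H_{cont}^\pm(\tau)$. By the character formulas, $H^\pm=H^\pm_{cont}+H^\pm_{disc}$ is a continuous primitive of $\kappa^\pm$, and $H^\pm(-\tau)=\mp H^\pm(\tau)$. Take a smooth function $\chi$ with $\chi(\tau)+\chi(-\tau)=1$ and $\chi(\tau)=0$ for $\tau\le-1$, and put $h^\pm(u)=(\chi H^\pm)(u+2)$. Then \eqref{eq:kh} holds. Integrability of $(h^\pm)'$ on compact sets follows from the bound on the characters, and at infinity it will follow from \eqref{eq:hest}.

Assume $\|m\|_{p,\beta}=1$. For $u=2\cosh t-2$ we have $u\partial_u=\tanh(t/2)\partial_t$, and for $u=2\cos\theta-2$ we have $u\partial_u=\tan(\theta/2)\partial_\theta$. So \eqref{eq:hest} follows if we show, for $j\le7$, that
\begin{equation}\label{eq:Hest}
\begin{aligned}
|\partial_t^jH^\pm(2\cosh t)|&\lesssim t^{\beta-1-j},&&0<t\le1,\\
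|\partial_t^jH^\pm(2\cosh t)|&\lesssim e^{-\sigma t}t^{-2},&&t\ge1,\\
|\partial_\theta^jH^\pm(2\cos\theta)|&\lesssim\theta^{\beta-1-j},&&0<\theta\le2\pi/3 .
\end{aligned}
\end{equation}

\emph{The continuous part.} The third bound is trivial. The function $b(\la)=m(\frac12+i\la)\nu^\pm(\la)/\la$ is odd, so the integral defining $H^\pm_{cont}$ equals $\frac1{2i}\,\mathrm{p.v.}\!\int_\RR b(\la)e^{2i\la t}\,d\la$. Move the contour to $\Ima\la=\sigma/2$. The only pole involved is that of $\coth\pi\la$ at $0$, and its contribution cancels $c^-$. Hence
\[
H^\pm_{cont}(2\cosh t)=\frac{e^{-\sigma t}}{2i}B(t),\qquad B(t)=\int_\RR b(\la+i\sigma/2)\,e^{2i\la t}\,d\la .
\]
The amplitude of $B^{(j)}$ is a symbol of order $j-\beta$. For $t\ge1$, integrating by parts $j+2$ times gives $|B^{(j)}(t)|\lesssim t^{-2}$. For $t\le1$, split the integral smoothly at $|\la|\approx1/t$, estimate the inner part directly and integrate by parts $j+2$ times in the outer part. Both parts are $O(t^{\beta-1-j})$.

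\emph{The discrete part.} Let $F(z)=\sum_{s\in\DD^\pm}m(s)z^{2s-1}$. Then $(z\partial_z)^jF(z)$ is $z$ or $z^2$ times a series $\sum_{l\ge0}b_lz^{2l}$ with $|\Delta^ib_l|\lesssim(1+l)^{j-\beta-i}$ for $i\le j+1$. Split this series smoothly at $l\approx|1-z^2|^{-1}$, estimate the inner part directly and sum by parts $j+1$ times in the outer part. This gives
\[
|(z\partial_z)^jF(z)|\lesssim|z|\,|1-z^2|^{\beta-1-j},\qquad|z|\le1,\quad z\ne\pm1 .
\]
Taking $z=e^{-t}$ and $z=e^{\pm i\theta}$ we obtain \eqref{eq:Hest} for $H^\pm_{disc}$.
\end{proof}

\begin{lem}\label{lem:fourier}
Let $h$ be one of the functions $h^\pm$. Then
\[
\big|(\omega\partial_\omega)^j\,\widehat{h'}(\omega)\big|\lesssim\|m\|_{p,\beta}\,\varpi(1/|\omega|),\qquad\omega\ne0,\quad0\le j\le5 .
\]
\end{lem}

\begin{proof}
Assume $\|m\|_{p,\beta}=1$ and let $h_j=(u\partial_u)^jh$. Since $uh_j(u)\to0$ as $u\to0$, the pointwise and distributional meanings of $h_j$ agree. Hence $(\omega\partial_\omega)^j\widehat{h'}=(-1)^ji\omega\,\widehat{h_j}$ as distributions. Put $U=1/|\omega|$ and split $h_j$ smoothly at $|u|\approx U$. Integrating by parts twice in the outer part, and using \eqref{eq:hest}, we get
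\[
|\widehat{h_j}(\omega)|\lesssim\int_0^{2U}\varpi(u)\,du+U^2\int_U^\infty\varpi(u)\,\frac{du}{u^2}\lesssim U\varpi(U).\qedhere
\]
\end{proof}

\section{Estimates for functions of the trace}\label{sec:est}

In this section we bound the convolution operators whose kernels are Littlewood--Paley pieces in the variable $\tr g-2$.

\subsection{Local smoothing}
The following theorem is the constant coefficient case of \cite[Theorem 1.4]{GLMX}, after rescaling. For the circular cone it is due to Guth, Wang and Zhang \cite{GWZ}, whose square function estimate implies it by the argument of Mockenhaupt, Seeger and Sogge \cite{MSS}.

\begin{thm}[\cite{GWZ,GLMX}]\label{thm:LS}
Let $\phi$ be a smooth real function on an open cone $\Gamma\subset\RR^2\setminus\{0\}$, homogeneous of degree one, whose Hessian has rank one everywhere. If $a\in C_c^\infty(\Gamma)$ and $\ve>0$, then
\[
\int_{-R}^R\|e^{it\phi(D)}a(D)h\|_{L^4(\RR^2)}^4\,dt\le C R^{1+\ve}\|h\|_{L^4(\RR^2)}^4,\qquad R\ge1 .
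\]
\end{thm}

In \cite{GLMX} the left side is localized to a square of side $R$. The localization is removed by summing over such squares, because the kernel of $e^{it\phi(D)}a(D)$ decays rapidly outside $|(x,y)|\lesssim R$.

The theorem applies to $\phi=\sqrt{\xi\eta}$ on $\{\xi\eta>0\}$. We need it, however, for frequencies in the noncompact set $\{\xi\eta\approx1\}$. A related summation over hyperbolic dilations was carried out by Carbery \cite{Ca} for Bochner--Riesz means. Our argument splits a square function into high and low frequencies, a device also used in \cite{GWZ}.

\begin{lem}\label{lem:boost}
Let $\chi\in C_c^\infty(0,\infty)$ and $\ve>0$. If $\mu,\ell>0$ and $\mu\ell\ge1$, then
\[
\frac1\ell\int_{-\ell}^\ell\big\|e^{it\sqrt\Box}\chi(\Box/\mu^2)h\big\|_{L^4(\RR^2)}^4\,dt\lesssim(\mu\ell)^\ve\|h\|_{L^4(\RR^2)}^4 .
\]
\end{lem}

\begin{proof}
By scaling we may take $\mu=1$ and $\ell=R\ge1$. Choose a real $\varphi\in C_c^\infty(\RR^*)$ with $\sum_{i\in\ZZ}\varphi(2^{-i}\xi)^2=1$ for $\xi\neq0$. Put
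\[
h_i=\varphi(2^{-i}D_x)h,\qquad U_i(t)=e^{it\sqrt\Box}\chi(\Box)\varphi(2^{-i}D_x).
\]
For a function $v$ on $\RR^2$ write $v^{(i)}(x,y)=v(2^ix,2^{-i}y)$. This change of variables preserves Lebesgue measure and $\Box$, and conjugates $U_0(t)$ to $U_i(t)$. Theorem \ref{thm:LS} and the Littlewood--Paley inequality in $x$ therefore give
\begin{equation}\label{eq:diag}
\sum_i\int_{-R}^R\|U_i(t)h_i\|_4^4\,dt\lesssim R^{1+\ve/2}\sum_i\|h_i\|_4^4\lesssim R^{1+\ve/2}\|h\|_4^4 .
\end{equation}

Fix $|t|\le R$ and let $g_i=|U_i(t)h_i|^2$. Again by Littlewood--Paley theory,
\begin{equation}\label{eq:LP}
\|e^{it\sqrt\Box}\chi(\Box)h\|_4^4=\Big\|\sum_iU_i(t)h_i\Big\|_4^4\lesssim\Big\|\sum_ig_i\Big\|_2^2 .
\end{equation}
Let $\Phi=R^{-2}\Phi_0(\cdot/R)$, where $\Phi_0$ is a fixed Schwartz function whose Fourier transform is $1$ on $[-1,1]^2$. We split $g_i=(g_i-g_i*\Phi^{(i)})+g_i*\Phi^{(i)}$.

The Fourier transform of $g_i$ is supported in $\{|\xi|\le C2^i,\ |\eta|\le C2^{-i}\}$. Hence that of $g_i-g_i*\Phi^{(i)}$ is supported in
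\[
\{2^i/R\le|\xi|\le C2^i\}\cup\{2^{-i}/R\le|\eta|\le C2^{-i}\}.
\]
Each point lies in $O(\log2R)$ of these sets. By Plancherel's theorem,
\begin{equation}\label{eq:high}
\Big\|\sum_i(g_i-g_i*\Phi^{(i)})\Big\|_2^2\lesssim\log(2R)\sum_i\|g_i\|_2^2=\log(2R)\sum_i\|U_i(t)h_i\|_4^4 .
\end{equation}

For the low frequencies let $v(z)=R^{-2}(1+|z|^2/R^2)^{-2}$, $z\in\RR^2$, so that $|\Phi|\lesssim v$. The derivatives of order $k$ of the symbol of $U_0(t)$ are $O(R^k)$. By the Plancherel and Leibniz formulas, $U_0(t)$ and its adjoint are uniformly bounded on $L^2(v^{-1}dz)$. By duality the same holds on $L^2(v\,dz)$. Translation invariance now gives $|U_0(t)f|^2*v\lesssim|f|^2*v$ pointwise for every $f$, and consequently
\[
|g_i*\Phi^{(i)}|\lesssim|h_i|^2*v^{(i)} .
\]
Convolution with $v^{(i)}$ is dominated, uniformly in $i$ and $R$, by the strong maximal operator $M_*$, which is bounded on $L^2(\RR^2)$. Thus
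\begin{equation}\label{eq:low}
\Big\|\sum_ig_i*\Phi^{(i)}\Big\|_2\lesssim\sup_{\|f\|_2=1}\int\sum_i|h_i|^2\,M_*f\lesssim\Big\|\sum_i|h_i|^2\Big\|_2\lesssim\|h\|_4^2 .
\end{equation}
Insert \eqref{eq:high} and \eqref{eq:low} in \eqref{eq:LP}, integrate in $t$, and use \eqref{eq:diag}.
\end{proof}

\subsection{The dyadic kernels}
We first record the behaviour of a Bessel type integral.

\begin{lem}\label{lem:I}
Let $w$ be supported in $[1/2,2]$ with $\|w\|_{C^3}\le1$, and set
\[
I(a,b)=\int_0^\infty w(\omega)\,e^{i(a\omega+b/\omega)}\,\frac{d\omega}\omega,\qquad a,b\in\RR .
\]
Then
\[
I(a,b)=E_a(b)+\mathbf 1_{\{|a|\ge1\}}\,|a|^{-1/2}e^{2ia\sqrt{b/a}}A_a(b/a),
\]
where $|(b\partial_b)^jE_a(b)|\lesssim(1+|a|)^{-1}$ for $j\le2$, $A_a$ is supported in $[1/8,8]$, and $\|A_a\|_{C^2}\lesssim1$.
\end{lem}

\begin{proof}
Let $\chi_0\in C_c^\infty(1/8,8)$ be equal to $1$ on $[1/6,6]$. Put $E_a(b)=I(a,b)$ if $|a|<1$, and $E_a(b)=(1-\chi_0(b/a))I(a,b)$ if $|a|\ge1$. On the support of $E_a$, either $|a|+|b|\le7$, or the derivative of the phase satisfies $|a-b/\omega^2|\gtrsim|a|+|b|$. Three integrations by parts give $|\partial_b^jI|\lesssim(1+|a|+|b|)^{-3}$ there for $j\le2$. This proves the bound for $E_a$.

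If $v=b/a\in[1/8,8]$, substitute $\omega=\sqrt v\,e^t$ and then $z=2v^{1/4}\sinh(t/2)$. The phase becomes $2a\sqrt v+az^2$, so
\[
I(a,b)=e^{2ia\sqrt v}\int\tilde w(v,z)\,e^{iaz^2}\,dz,
\]
where $\tilde w$ is bounded in $C^3$ and supported in $|z|\lesssim1$. By van der Corput's lemma, the last integral and its first two derivatives in $v$ are $O(|a|^{-1/2})$.
\end{proof}

\begin{pro}\label{pro:key}
Let $4/3<p<4$, $p\ne2$, and $\ve>0$. For $W>0$ and $w\in C^3(\RR)$ supported in $\{1/2\le|\omega|\le2\}$ set
\[
k_{w,W}(g)=\int_\RR w(\omega/W)\,e^{i\omega(\tr g-2)}\,d\omega,\qquad g\in G.
\]
Then
\[
\|k_{w,W}\|_{Cv_p}\lesssim\|w\|_{C^3}\times\begin{cases}W^{-\sigma},&W\le1,\\ W^{-1/2+\ve},&W\ge1.\end{cases}
\]
\end{pro}

\begin{proof}
Since $\tr g^{-1}=\tr g$, the convolution operator is its own transpose. We may therefore assume that $2<p<4$, so that $\sigma=1-2/p$. We may also assume that $\sigma+\ve<1/2$, that $\|w\|_{C^3}\le1$ and, by complex conjugation, that $w$ is supported in $[1/2,2]$. It is enough to consider $f\in\mD(G)$ supported in the range of the coordinates $(x,y,r)$.

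\emph{Step 1: passage to the plane.} The Fourier transform of $e^{-i\alpha xy}$ on $\RR^2$ is $2\pi|\alpha|^{-1}e^{i\xi\eta/\alpha}$. We apply this with $\alpha=\omega/(rr')$. By \eqref{eq:trace}, the function $(f*k_{w,W})(\cdot,\cdot,r)$ is a constant multiple of
\[
\int_{\RR^*}|rr'|\,I\Big(\frac{W(r-r')^2}{rr'},\frac{rr'\Box}W\Big)f(\cdot,\cdot,r')\,\frac{dr'}{|r'|^3}.
\]
Let $\mL^p=L^p(\RR^2\times\RR^*,dx\,dy\,dr/|r|)$. The map that sends $f$ to $F(r)=|r|^{-2/p}f(\cdot,\cdot,r)$ is, up to a constant, an isometry of $L^p(G)$ onto $\mL^p$. So we have to bound on $\mL^p$ the operator
\begin{equation}\label{eq:T}
\mT F(r)=\int_{\RR^*}|q|^\sigma I\Big(a,\frac{rr'\Box}W\Big)F(r')\,\frac{dr'}{|r'|},\qquad q=\frac r{r'},\quad a=\frac{W(q-1)^2}q .
\end{equation}
We split it according to Lemma \ref{lem:I}.

\emph{Step 2: the non-oscillatory part.} By \eqref{eq:marc} and Young's inequality on the group $\RR^*$, the term $E_a$ contributes an operator of norm at most a constant times
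\[
\int_{\RR^*}\frac{|q|^\sigma}{1+W(q-1)^2/|q|}\,\frac{dq}{|q|}\lesssim\begin{cases}W^{-\sigma},&W\le1,\\W^{-1/2},&W\ge1.\end{cases}
\]

\emph{Step 3: dyadic pieces of the oscillatory part.} What remains has the operator-valued kernel
\[
\mathcal K(r,r')=|q|^\sigma|a|^{-1/2}A_a\Big(\frac{q^2r'^2\,\Box}{W^2(q-1)^2}\Big)e^{it\sqrt\Box},\qquad t=2\sgn(q)\,|r-r'|,
\]
restricted to $|a|\ge1$. Fix $j\ge0$ and put $\Lambda=2^j/W$. The condition $2^j\le|a|<2^{j+1}$ reads $\Lambda\le(q-1)^2/|q|<2\Lambda$. Let $J$ be the set of such $q$ with $|q|\ge1$, or the set of such $q$ with $|q|<1$. On $J$ we have $|q|\approx q_0$ and $|q-1|\approx d$, and $\int_Jdq/|q|\lesssim\mathfrak m$, where
\begin{equation}\label{eq:cases}
(q_0,d,\mathfrak m)=\begin{cases}(1,\Lambda^{1/2},\Lambda^{1/2}),&\Lambda\le1,\\
(\Lambda,\Lambda,1),&\Lambda>1,\ |q|\ge1,\\
(\Lambda^{-1},1,1),&\Lambda>1,\ |q|<1.\end{cases}
\end{equation}
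In all three cases $Wd^2/q_0=2^j$. Let $\mT_J$ be the operator with kernel $\mathcal K(r,r')\mathbf 1_J(r/r')$ with respect to $dr'/|r'|$. Keeping $\sigma$ fixed, we estimate it on $\mL^2$ and on $\mL^4$. By the Plancherel theorem and Young's inequality,
\begin{equation}\label{eq:L2}
\|\mT_J\|_{\mL^2\to\mL^2}\lesssim\mathfrak m\,q_0^\sigma\,2^{-j/2}.
\end{equation}

Now fix $r'$, and set $\mu=Wd/(q_0|r'|)$ and $\ell=Cd|r'|$, with $C$ a large absolute constant. Then $\mu\ell=C2^j$, and $|t|\le\ell$ whenever $q\in J$. For these $q$ the symbol of the factor $A_a$ is supported where $\xi\eta\approx\mu^2$. So this factor is unchanged if we multiply it by $\chi(\Box/\mu^2)$, for a suitable fixed $\chi\in C_c^\infty(0,\infty)$. It is also uniformly bounded on $L^4(\RR^2)$, by \eqref{eq:marc}. The map $r\mapsto t$ is at most two-to-one, and $|r|\approx q_0|r'|$. Hence, by Lemma \ref{lem:boost},
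\begin{align*}
\int_{r/r'\in J}\|\mathcal K(r,r')h\|_4^4\,\frac{dr}{|r|}
&\lesssim\frac{q_0^{4\sigma}2^{-2j}}{q_0|r'|}\int_{-\ell}^\ell\|e^{it\sqrt\Box}\chi(\Box/\mu^2)h\|_4^4\,dt\\
&\lesssim q_0^{4\sigma}\,2^{-2j}\,\frac d{q_0}\,2^{4\ve j}\,\|h\|_4^4 .
\end{align*}
On the other hand, H\"older's inequality gives
\[
\|\mT_JF(r)\|_4^4\lesssim\mathfrak m^3\int_{r/r'\in J}\|\mathcal K(r,r')F(r')\|_4^4\,\frac{dr'}{|r'|}.
\]
Integrating this in $r$ and applying the previous bound with $h=F(r')$, we obtain
\begin{equation}\label{eq:L4}
\|\mT_J\|_{\mL^4\to\mL^4}\lesssim\mathfrak m^{3/4}(d/q_0)^{1/4}q_0^\sigma\,2^{-j/2+\ve j}.
\end{equation}

\emph{Step 4: summation.} We have $1/p=(1-2\sigma)/2+2\sigma/4$. Interpolating between \eqref{eq:L2} and \eqref{eq:L4}, and using \eqref{eq:cases}, we get
\[
\|\mT_J\|_{\mL^p\to\mL^p}\lesssim\mathfrak m^{1-\sigma/2}(dq_0)^{\sigma/2}\,2^{-j/2+\ve j}\le2^{-j/2+\ve j}\times\begin{cases}\Lambda^{1/2},&\Lambda\le1,\\\Lambda^\sigma,&\Lambda>1.\end{cases}
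\]
The sum over all $j\geq0$ and both choices of $J$ is therefore at most a constant times
\[
W^{-1/2}\sum_{1\le2^j\le W}2^{\ve j}+W^{-\sigma}\sum_{j\ge0,\ 2^j>W}2^{(\sigma+\ve-1/2)j}.
\]
The last series converges because $\sigma+\ve<1/2$; this is where $p<4$ is decisive. The total is $O(W^{-\sigma})$ for $W\le1$ and $O(W^{-1/2+\ve})$ for $W\ge1$.
\end{proof}

\section{A necessary condition on semisimple groups}\label{sec:rigid}

In this section only, $G$ is any connected semisimple Lie group with finite centre and no compact factors.

\begin{thm}\label{thm:rigid}
If $1<p\le4/3$ or $4\le p<\infty$, then every bounded bi-invariant operator on $L^p(G)$ is a linear combination of translations by central elements.
\end{thm}

The idea is that such an operator is also bounded for a mixed norm on the open Bruhat cell. For $p\ge4$, a continuous function with finite mixed norm must vanish on the boundary of the cell.

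Let $P=MAN$ be a minimal parabolic subgroup, $\Nb$ the opposite of $N$, and $\rho$ the half sum of the positive restricted roots with multiplicities. Then $G$ is the disjoint union of the cells $\Nb wP$, where $w$ runs over representatives of the Weyl group, and $\mO=\Nb P$ is the open cell. The complement of $\mO$ is the closure of the union of the cells $\Nb w_\alpha P$, where $w_\alpha$ represents the reflection in a simple root $\alpha$; see \cite[\S3]{BT}.

The group $H=(\Nb M)\times N$ is amenable and unimodular, and it acts on $G$ by $(b,n)\cdot g=bgn^{-1}$. The map $(h,a)\mapsto h\cdot a$ is a diffeomorphism of $H\times A$ onto $\mO$, under which $dg=a^{2\rho}\,dh\,da$; see \cite[Chapter V]{Kn}. We write $a(g)$ for the $A$-component of $g\in\mO$. For a function $F$ on $G$ put
\[
\Phi_F(a)=\int_H|F(h\cdot a)|^2\,dh,\qquad\mathcal N_p(F)=\int_A\Phi_F(a)^{p/2}\,a^{2\rho}\,da .
\]
The first lemma adapts an argument of Herz and Rivi\`ere \cite{HR}.

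\begin{lem}\label{lem:mixed}
Let $T$ be a bounded bi-invariant operator on $L^p(G)$, $1<p<\infty$. If $f\in C_c^\infty(\mO)$, then $\mathcal N_p(Tf)<\infty$.
\end{lem}

\begin{proof}
For a compact set $E\subset H$ let $S_EF(g)=\big(\int_E|F(h\cdot g)|^2\,dh\big)^{1/2}$. The operator $T$ commutes with the action of $H$. By the Marcinkiewicz--Zygmund theorem it extends to $L^2(E)$-valued functions with the same norm. Hence $\|S_ETf\|_p\le\|T\|\,\|S_Ef\|_p$.

Choose a compact $C\subset H$ with $\supp f\subset C\cdot A$, and let $C'\subset H$ be any compact set. By amenability \cite{EG} there is a compact $B\subset H$ of positive measure with $|BC'^{-1}C|\le2|B|$. Take $E=C'B^{-1}$. Then $S_Ef(h'\cdot a)^2\le\Phi_f(a)$, and it vanishes unless $h'\in E^{-1}C=BC'^{-1}C$. Thus $\|S_Ef\|_p^p\le2|B|\,\mathcal N_p(f)$. If $h'\in B$, then $Eh'\supset C'$, so that
\[
S_ETf(h'\cdot a)^2\ge\int_{C'}|Tf(h\cdot a)|^2\,dh .
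\]
It follows that
\[
\int_A\Big(\int_{C'}|Tf(h\cdot a)|^2\,dh\Big)^{p/2}a^{2\rho}\,da\le2\|T\|^p\mathcal N_p(f)<\infty .
\]
Now let $C'$ increase to $H$.
\end{proof}

\begin{lem}\label{lem:blow}
Let $p\ge4$. If $F$ is continuous on $G$ and $F(w_\alpha)\ne0$ for a simple root $\alpha$, then $\mathcal N_p(F)=\infty$.
\end{lem}

\begin{proof}
Write $\Nb=\Nb'\Nb_\alpha$, where $\Nb_\alpha$ corresponds to the roots $-\alpha,-2\alpha$ and $\Nb'$ to the other negative roots. The group $\Nb'$ is normalized by $w_\alpha$. By the Bruhat decomposition in rank one, $w_\alpha v\in\mO$ for $v\in\Nb_\alpha\setminus\{e\}$.

Let $H_\alpha$ be the coroot, $b_t=\exp(tH_\alpha)$ and $Q=2\rho(H_\alpha)>0$. Conjugation by $b_t$ contracts $\Nb_\alpha$ to $e$ as $t\to+\infty$. Since $\alpha$ is simple, it multiplies the Haar measure of $\Nb_\alpha$ by $e^{-Qt}$. From $w_\alpha b_t=b_{-t}w_\alpha$ we get
\begin{equation}\label{eq:hom}
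a(w_\alpha b_tvb_{-t})=b_{-2t}\,a(w_\alpha v).
\end{equation}

Fix a compact set $V\subset\Nb_\alpha\setminus\{e\}$ of positive measure, and small compact neighbourhoods $B'$ and $B$ of $e$ in $\Nb'$ and $P$. Put
\[
E_t=w_\alpha B'(b_tVb_{-t})B .
\]
The measure of $E_t$ is a positive constant times $e^{-Qt}$. For large $t$ we have $|F|\ge\frac12|F(w_\alpha)|$ on $E_t$. By \eqref{eq:hom}, $E_t\subset H\cdot I_t$ with $I_t=b_{-2t}I_0$, where $I_0\subset A$ is a fixed compact set of positive measure. Therefore, with constants independent of $t$,
\[
\int_{I_t}\Phi_F(a)\,a^{2\rho}\,da\gtrsim e^{-Qt},\qquad\int_{I_t}a^{2\rho}\,da\approx e^{-2Qt}.
\]
H\"older's inequality gives
\[
\int_{I_t}\Phi_F(a)^{p/2}a^{2\rho}\,da\gtrsim e^{-Qtp/2}\,e^{-2Qt(1-p/2)}=e^{Qt(p/2-2)}\ge1 .
\]
Since $I_t$ leaves every compact set as $t\to\infty$, the integral over $A$ diverges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
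By transposition we may assume that $p\ge4$. Let $T$ be bounded and bi-invariant. For $f\in\mD(G)$ all invariant derivatives of $Tf$ are in $L^p$, so $Tf$ is smooth. The functional $\kappa(f)=Tf(e)$ is a conjugation-invariant distribution, and $Tf(g)=\kappa(f(g\,\cdot))$.

By Lemmas \ref{lem:mixed} and \ref{lem:blow}, $Tf(w_\alpha)=0$ for all $f\in C_c^\infty(\mO)$ and all simple $\alpha$. The space $C_c^\infty(\mO)$ is invariant under left translation by $\Nb$ and right translation by $P$. Hence $Tf$ vanishes on each cell $\Nb w_\alpha P$, and by continuity on all of $G\setminus\mO$. This means that
\[
gx\notin\mO\qquad\text{whenever }g\notin\mO\text{ and }x\in\supp\kappa .
\]
Suppose that some $x\in\supp\kappa$ is not in $P$. Then $x=p_1wp_2$, with $p_1,p_2\in P$ and $w$ non-trivial in the Weyl group. The element $g=w^{-1}p_1^{-1}$ is not in $\mO$, but $gx=p_2$ is, a contradiction.

So $\supp\kappa$ lies in $P$, and hence in the closed normal subgroup $\bigcap_{g}gPg^{-1}$. As $P$ contains no noncompact simple factor of $G$, and $G$ has no compact factors, this subgroup is discrete and therefore central. Thus $T$ is a finite sum of central translations composed with differential operators. Testing on functions with small support, we see that boundedness forces these operators to have order zero.
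\end{proof}

\section{Multipliers of $\Omega$ on $L^p$}\label{sec:mult}

We return to $G=SL(2,\RR)$ and prove the multiplier theorem.

\begin{thm}\label{thm:mult}
Let $4/3<p<4$, $p\ne2$, and $\beta>0$. If $m\in\mM_{p,\beta}$, then $T_m$ extends to a bounded operator on $L^p(G)$, and
\[
\|T_mf\|_{L^p}\le C_{p,\beta}\,\|m\|_{p,\beta}\,\|f\|_{L^p}.
\]
\end{thm}

\begin{remark1}
The range of $p$, the width of the strip and the condition $\beta>0$ are all sharp. For $p$ this is Theorem \ref{thm:rigid}. Holomorphy in the interior of $S_{\delta(p)}$ is necessary already on $K$-invariant functions, by \cite{CS}; see also \cite[Proposition 5.2]{RW}. The failure at $\beta=0$ is Proposition \ref{pro:zero} below.
\end{remark1}

\begin{remark2}
The theorem concerns functions of $\Omega$. It extends at once to bi-invariant operators that use different symbols on the two principal series, or on the holomorphic and antiholomorphic discrete series. One composes with the projections $\sum_{n\in\ZZ}\mP_n$ and $\sum_{n>0}\mP_n$, which are bounded on $L^p$ by the theorem of M.~Riesz on the circle $K$.
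\end{remark2}

\subsection{Proof of the multiplier theorem}
We prove a more precise statement, which will be needed in Section \ref{sec:joint}.

\begin{pro}\label{pro:exp}
Let $p$ and $\beta$ be as in Theorem \ref{thm:mult}. There are bi-invariant operators $R_i$ on $L^p(G)$, $i=1,2,\dots$, with $\sum_i\|R_i\|_{L^p\to L^p}<\infty$, and linear functionals $\ell_i$ on the rapidly decreasing functions, with $|\ell_i(m)|\le\|m\|_{p,\beta}$, such that
\[
T_mf=\sum_i\ell_i(m)R_if
\]
for all rapidly decreasing $m$ and all $f\in\mD(G)$.
\end{pro}

\begin{proof}
We may assume that $\beta<1$. By \eqref{eq:kappa} and \eqref{eq:kh}, $T_m$ is a signed sum of four operators. Each is the convolution with $h'(\tr g-2)$, where $h=h^+$ or $h=h^-$, possibly composed with the translation by $-e$. It suffices to expand one such convolution.

Let $W$ range over the integer powers of $2$. Choose a smooth even function $\psi$, supported in $\{2/3\le|\omega|\le3/2\}$, with $\sum_W\psi(\omega/W)=1$ for $\omega\neq0$. Let $\tilde\psi$ be smooth, supported in $\{1/2\le|\omega|\le2\}$ and equal to $1$ on $\supp\psi$. Put $w_l(\omega)=e^{il\omega}\tilde\psi(\omega)$ for $l\in\ZZ$. Expanding in a Fourier series on $[-\pi,\pi]$ and using Lemma \ref{lem:fourier}, we get
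\[
\psi(\omega)\widehat{h'}(W\omega)=\sum_{l\in\ZZ}c_{W,l}(m)\,w_l(\omega),\qquad|c_{W,l}(m)|\lesssim\frac{\varpi(1/W)}{(1+|l|)^5}\,\|m\|_{p,\beta},
\]
where $c_{W,l}$ is linear in $m$. Since $h'\in L^1(\RR)$, its Littlewood--Paley series converges to it in $L^1_{loc}(\RR)$. Hence, by \eqref{eq:pull},
\[
h'(\tr g-2)=\frac1{2\pi}\sum_W\sum_lc_{W,l}(m)\,k_{w_l,W}(g).
\]
Here the inner sum converges uniformly and the outer one in $L^1_{loc}(G)$.

Finally, $\|w_l\|_{C^3}\lesssim(1+|l|)^3$. Proposition \ref{pro:key} with $\ve=\beta/4$ gives
\[
\sum_{W,l}\frac{\varpi(1/W)}{(1+|l|)^5}\,\|k_{w_l,W}\|_{Cv_p}\lesssim\sum_{W\le1}\big(1+\log(1/W)\big)^{-2}+\sum_{W\ge1}W^{-\beta/4}<\infty .
\]
The proposition follows after normalizing the coefficients and relabelling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
For rapidly decreasing $m$ the estimate follows from Proposition \ref{pro:exp}. For general $m$ and $0<\ve\le1$ set
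\begin{equation}\label{eq:approx}
m^\ve(s)=\begin{cases}m(s)\,e^{\ve(s-1/2)^2},&s\in S_{\delta(p)},\\m(s)\,e^{-\ve s},&s\in\DD.\end{cases}
\end{equation}
Then $m^\ve$ is rapidly decreasing, and $\|m^\ve\|_{p,\beta}\lesssim\|m\|_{p,\beta}$ uniformly in $\ve$. Moreover $T_{m^\ve}f\to T_mf$ in $L^2$ as $\ve\to0$. We conclude by Fatou's lemma along a subsequence.
\end{proof}

\subsection{The discrete series}
We can now prove the result announced in the introduction.

\begin{cor}\label{cor:main}
Let $1<p<\infty$, and let $\pi$ be a discrete series representation of $G=SL(2,\RR)$. The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $4/3<p<4$;
\item[\rm(ii)] the orthogonal projection of $L^2(G)$ onto its $\pi$-isotypic subspace extends to a bounded operator on $L^p(G)$;
\item[\rm(iii)] there is a non-trivial bounded bi-invariant operator on $L^p(G)$.
\end{enumerate}
\end{cor}

\begin{proof}
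Assume (i); we may suppose that $p\neq2$. If $m$ is the indicator function of a point $s\in\DD$, then $T_m$ is the sum of the projections for $\pi_s^+$ and $\pi_s^-$. It is bounded on $L^p$ by Theorem \ref{thm:mult}. The $K$-types of these two representations have opposite signs, so Remark 2 gives (ii). The projection in (ii) is bi-invariant. It is non-trivial, because the only non-zero trivial projections are the identity and those onto even and odd functions. So (ii) implies (iii). Finally, (iii) implies (i) by Theorem \ref{thm:rigid}.
\end{proof}

The sum of all these projections behaves differently. The proof below is the transplantation method of Kenig, Stanton and Tomas \cite{KST}.

\begin{pro}\label{pro:zero}
The projection $\Pi$ onto the whole discrete series is unbounded on $L^p(G)$ for every $p\in(1,\infty)\setminus\{2\}$. It equals $T_m$ with $m=\mathbf 1_{\DD}\in\mM_{p,0}$.
\end{pro}

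\begin{proof}
Write $z=(x,y,r)$ and $z_0=(0,0,1)$, and normalize Haar measure as $|r|^{-3}dz$. The formula
\[
J_R\phi(z)=R^{3/2}|r|^{3/2}\phi(R(z-z_0))
\]
defines a unitary map $L^2(\RR^3)\to L^2(G)$. Put $A_R=R^{-2}J_R^{-1}(\Omega-\frac18)J_R$, so that $J_R^{-1}\Pi J_R=\mathbf 1_{(-\infty,0)}(A_R)$.

Let $q$ be the principal symbol of $\Omega$ at $z_0$. It is a quadratic form of signature $(2,1)$. For $\phi\in C_c^\infty(\RR^3)$ we have $A_R\phi\to q(D)\phi$ in $L^2$ as $R\to\infty$. These functions form a core for $q(D)$, so $A_R\to q(D)$ in the strong resolvent sense. As $0$ is not an eigenvalue of $q(D)$, it follows that $J_R^{-1}\Pi J_R\to\mathbf 1_{\{q<0\}}(D)$ strongly.

For $\phi,\psi\in C_c^\infty(\RR^3)$ we have $\|J_R\phi\|_{L^p(G)}\|J_R\psi\|_{L^{p'}(G)}\to\|\phi\|_p\|\psi\|_{p'}$. If $\Pi$ were bounded on $L^p(G)$, the indicator function of the solid light cone would therefore be a multiplier of $L^p(\RR^3)$. By de Leeuw's restriction theorem \cite{dL}, that of a disc would be a multiplier of $L^p(\RR^2)$. This contradicts \cite{F}.
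\end{proof}

\section{Joint spectral multipliers of $(L,-iX)$ and the spectrum of $\Omega$}\label{sec:joint}

Writing $m_n(s)=M(n^2+\gamma(s),n)$, the operator \eqref{eq:joint} becomes $\sum_nT_{m_n}\mP_n$.

\begin{thm}\label{thm:joint}
Let $4/3<p<4$, $p\ne2$, and $\beta>0$. Suppose that the functions $m_n\in\mM_{p,\beta}$, $n\in\frac12\ZZ$, satisfy
\[
B=\sup_n\|m_n\|_{p,\beta}+\sup_{j\ge0}\sum_{2^j\le|n|<2^{j+1}}\|m_{n+1}-m_n\|_{p,\beta}<\infty .
\]
Then $\sum_nT_{m_n}\mP_n$ is bounded on $L^p(G)$, with norm at most $C_{p,\beta}B$.
\end{thm}

\begin{proof}
The map $m\mapsto m^\ve$ in \eqref{eq:approx} is linear and uniformly bounded on $\mM_{p,\beta}$. So we may assume that each $m_n$ is rapidly decreasing. Let $f\in\mD(G)$ have finitely many $K$-types; such functions are dense in $L^p$. By Proposition \ref{pro:exp},
\[
\sum_nT_{m_n}\mP_nf=\sum_iR_i\Big(\sum_n\ell_i(m_n)\mP_nf\Big).
\]
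For each $i$, the scalar sequence $n\mapsto\ell_i(m_n)$ satisfies the classical Marcinkiewicz condition with constant $B$, separately on $\ZZ$ and on $\frac12+\ZZ$. Applying the Marcinkiewicz theorem on the circles $gK$, we find that the inner sum has $L^p$ norm $\lesssim B\|f\|_p$. It remains to sum in $i$.
\end{proof}

\begin{remark}
In particular $\|T_m\mP_n\|_{L^p\to L^p}\le C_{p,\beta}\|m\|_{p,\beta}$, with a constant independent of $n$. This is the uniformity asked about in \cite{RW}, for multipliers of negative order and $4/3<p<4$. Taking $m_n$ independent of $n$, we see from Theorem \ref{thm:rigid} and Proposition \ref{pro:zero} that Theorem \ref{thm:joint} fails if $\delta(p)\ge1/4$ or $\beta=0$.
\end{remark}

Finally, let $\Omega_p$ be the closure in $L^p(G)$ of $\Omega$ on $\mD(G)$. Its domain consists of all $f\in L^p$ such that $\Omega f\in L^p$ in the sense of distributions. Indeed, convolution on the right with an approximate identity commutes with $\Omega$ and produces functions with all left-invariant derivatives in $L^p$. One then multiplies by cutoff functions with uniformly bounded left-invariant derivatives. In particular the transpose of $\Omega_p$ is $\Omega_{p'}$.

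\begin{thm}\label{thm:spec}
Let $1<p<\infty$. The spectrum of $\Omega_p$ is $\gamma[S_{\delta(p)}\cup\DD]$ if $4/3<p<4$, and it is $\CC$ otherwise.
\end{thm}

\begin{proof}
The case $p=2$ follows from the Plancherel theorem, and by transposition we may assume that $p>2$.

Let $p\ge4$. A resolvent of $\Omega_p$ would be bi-invariant, hence trivial by Theorem \ref{thm:rigid}. Then $\Omega$ would act as a scalar on even functions, which is absurd.

Let $2<p<4$. If $\zeta\notin\gamma[S_{\delta(p)}\cup\DD]$, then $m=(\gamma-\zeta)^{-1}$ belongs to $\mM_{p,2}$. So $T_m$ is bounded on $L^p$ by Theorem \ref{thm:mult}. For $f\in\mD(G)$ we have $T_m(\Omega-\zeta)f=f=(\Omega-\zeta)T_mf$. By the two descriptions of the domain, $T_m$ is the inverse of $\Omega_p-\zeta$.

Conversely, for $s$ in the interior of $S_{\delta(p)}$ the zonal spherical function with parameter $s$ belongs to $L^p$. For $s\in\DD$ the $K$-finite matrix coefficients of $\pi_s^+$ belong to $L^2\cap L^\infty\subset L^p$. In both cases $\gamma(s)$ is an eigenvalue of $\Omega_p$. Since the spectrum is closed, it contains $\gamma[S_{\delta(p)}\cup\DD]$.
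\end{proof}

\end{document}
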